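\documentclass[12pt,a4paper,fleqn]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[in]{fullpage}
\usepackage{amssymb,amsthm,enumitem,parskip}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem{examples}[theorem]{Examples}
\setlist[enumerate,1]{label=\textit{\roman*)}}
\setlist[enumerate,2]{label=\textit{\alph*)}}

\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}\newcommand{\fq}{\mathfrak q}
\newcommand{\fu}{\mathfrak u}\newcommand{\ft}{\mathfrak t}
\newcommand{\cD}{\mathcal D}\newcommand{\cO}{\mathcal O}
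\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\QQ}{\mathbb Q}\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}\newcommand{\NN}{\mathbb N}
\newcommand{\PP}{\mathbf P}
\newcommand{\el}{_{\rm el}}\newcommand{\Et}{\widetilde E}
\newcommand{\Ups}{\Upsilon}\newcommand{\eps}{\varepsilon}
\newcommand{\<}{\langle}\renewcommand{\>}{\rangle}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\gr}{gr}

\title{Isomorphism and existence theorems for reductive group actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we reduce the birational classification of actions of a connected reductive group over a field $k$ of characteristic zero to actions with at most two spherical roots. To every action with Zariski dense rational points, Knop and Kr\"otz have attached a generalized Tits index, built from an elementary kernel and a root system. We prove that the action is determined by its elementary kernel together with one boundary degeneration for each simple root, and that a family of such degenerations comes from an action as soon as any two of its members do. The complexity is arbitrary; in particular, the results apply to all real spherical spaces. For spherical varieties over an algebraically closed field, they give a uniform reduction of Luna's classification to rank two. The main tools are Kostant's theorem on Lie algebra cohomology and a regularity argument along colors.
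\end{abstract}

\maketitle

{\setlength{\parskip}{0pt}\tableofcontents}

\section{Introduction}

We fix a field $k$ of characteristic zero and a connected reductive $k$-group $G$. Our subject is the classification of $G$-varieties over $k$ up to equivariant birational isomorphism. Between homogeneous varieties such an isomorphism is biregular, so this contains the conjugacy problem for subgroups of $G$. We prove, for actions, the two results in which the structure theory of reductive groups culminates: an isomorphism theorem and an existence theorem.

The principle behind the classical theorems (see \cite{BT65,Sat71,Tit66}) is that a reductive group is assembled from small pieces. It is generated by its anisotropic kernel and its subgroups of relative rank one, and the relations involve only two of these subgroups at a time.

Knop and Kr\"otz \cite{KK} have carried the invariants of that theory over to actions. To a $G$-variety $X$ with Zariski dense $X(k)$ they attach:
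\begin{itemize}[noitemsep]
\item a parabolic $k$-subgroup $Q_k(X)=LU$,
\item an $L$-variety $X\el$ with function field $k(X)^U$, the \emph{elementary kernel}, which is a torus bundle over the anisotropic kernel of $X$, and
\item a root system, whose set $\Sigma_k(X)$ of simple roots consists of the \emph{spherical roots} of $X$.
\end{itemize}
As they point out, these data do not determine $X$. We show what has to be added, and which data occur.

Every subset $I\subseteq\Sigma_k(X)$ gives rise to a \emph{boundary degeneration} $X_I$, the normal bundle of a suitable divisor at infinity. It has the same parabolic and the same elementary kernel as $X$, and its set of spherical roots is $I$. Now fix the parabolic $Q$ and the elementary kernel $E$, and allow only isomorphisms which induce the identity on $E$. Call two varieties with one spherical root each \emph{compatible} if they are the two degenerations $X_\sigma$, $X_\tau$ of a variety with $\Sigma_k(X)=\{\sigma,\tau\}$. Our main result (Theorem~\ref{thm:main}) says:
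\begin{itemize}
\item \emph{A $G$-variety $X$ is determined, up to a unique isomorphism, by the degenerations $X_\sigma$ with $\sigma\in\Sigma_k(X)$.}
\item \emph{Every finite set of pairwise compatible varieties with one spherical root is the set of degenerations $X_\sigma$ of a $G$-variety.}
\end{itemize}
No assumption is made on the complexity of $X$, and $G$ need not have a dense orbit. We do not list the varieties with one or two spherical roots. Like the anisotropic kernel, they are the input of the theorem.

To our knowledge, results of this kind were available only for spherical varieties, i.e., when a Borel subgroup has a dense orbit over an algebraic closure. There the milestones were the classifications in rank one by Akhiezer \cite{Akh83} and in rank two by Wasserman \cite{Was96}, and Luna's axioms for spherical systems \cite{Lun01}. Luna's conjecture that these systems classify was established by Losev \cite{Los09} (uniqueness) and by Bravi and Pezzini \cite{BP16} (existence). An approach through the moduli schemes of Alexeev and Brion \cite{AB05} is due to Cupit-Foutou \cite{CF09} and to Avdeev and Cupit-Foutou \cite{ACF18}. All of these proofs involve substantial case-by-case work. We use none of them, and our theorems reduce both halves of the conjecture to the case of two spherical roots.

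Over other fields, the forms of spherical varieties were studied by Borovoi and Gagliardi \cite{BG22}. The class which matters for harmonic analysis is larger, though. It consists of the \emph{$k$-spherical} varieties, on which only a minimal parabolic $k$-subgroup is required to have a dense orbit. For $k=\RR$, those with reductive isotropy group were classified by Knop, Kr\"otz, Pecher, and Schlichtkrull \cite{KKPS19}. Over an algebraic closure, $k$-spherical varieties can have any complexity. This is why we treat all actions at once.

Here is an outline of the proof. By the Local Structure Theorem, $X$ is birational to $U\times E$. The $G$-action is then encoded in the vector fields of the opposite nilradical $\fu^-$ along $E$. This extends the description of a spherical subalgebra as a graph, which goes back to Brion \cite{Bri90}. The vector fields satisfy a graded equation of Maurer--Cartan type (Section~\ref{sec:structure}), and the degrees which occur span the cone of spherical roots (Section~\ref{sec:val}). Failure of uniqueness or of existence is measured by a class in the first or second cohomology of $\fu^-$. Kostant's theorem restricts the possible degrees $\gamma$ of such a class (Section~\ref{sec:coh}). This use of Kostant's theorem is modeled on Tanaka's theory of parabolic geometries \cite{Tan79,CS09}; for spherical varieties, it also appears in \cite{CF09}.

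The cohomology groups in question do not all vanish, and the main difficulty is to show that the classes do. In each remaining degree there is a simple root $\alpha$ which is also a spherical root and satisfies $\<\gamma,\alpha^\vee\>>0$. The class is then a rational highest weight vector of negative weight for the corresponding group $SL(2)$, so it must have a pole along a color. In Section~\ref{sec:colors}, we develop the means to show that there is no such pole.

The two theorems are proved over an algebraically closed field in Sections~\ref{sec:iso} and \ref{sec:ex}, and over $k$ in Section~\ref{sec:k}. Finally, in Section~\ref{sec:sph}, we specialize to $k$-spherical varieties. There we also give a negative answer to a question of \cite{KK} on wonderful varieties over $\RR$.

\section{Notation}\label{sec:notation}

Let $K$ be an algebraic closure of $k$. All varieties are geometrically irreducible, and a $k$-variety is \emph{$k$-dense} if its rational points are Zariski dense. We regard $G$-varieties up to equivariant birational isomorphism. By Weil's theorem \cite{Wei55}, every birational action comes from a regular one. By Sumihiro's theorem \cite{Sum74}, we may replace a $G$-variety by a smooth subvariety of a projective space with linear action whenever this is convenient.

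We fix a minimal parabolic $k$-subgroup $P=MAN$, with $A$ a maximal split torus. Over $K$, we fix a maximal torus and a Borel subgroup with $A\subseteq T\subseteq B\subseteq P$. Let $S$ be the set of simple roots, $W$ the Weyl group, and $\varrho$ the half sum of the positive roots. For $\alpha\in S$, let $e_\alpha,h_\alpha,f_\alpha$ be an $\mathfrak{sl}_2$-triple. Angles refer to a $W$-invariant scalar product. Lie algebras are denoted by the corresponding Fraktur letters.

We use the following facts about a $k$-dense $G$-variety $X$.

\emph{The generic structure} (\cite[Prop.~4.5, Cor.~4.6]{KK}). There is a unique parabolic $k$-subgroup $Q=Q_k(X)\supseteq P$, with Levi decomposition $Q=LU$ and $MA\subseteq L$, such that $X$ is $Q$-birational to $Q\times^LX\el=U\times X\el$ for an \emph{elementary} $L$-variety $X\el$. Elementary means that the unipotent elements of $L(k)$ act trivially.

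\emph{The valuation cone} (\cite[\S\S5, 9, 10]{KK}, extending \cite{Bri90,Kno94}). Let $\Xi_k(X)$ be the lattice of weights of $A$ on $k(X\el)$. A $G$-invariant $\QQ$-valued valuation is \emph{$k$-central} if it is trivial on $K(X\el)^A$. These valuations form a cone $\cZ_k(X)\subseteq\Hom(\Xi_k(X),\QQ)$. It is a Weyl chamber, defined by the inequalities $\sigma\le0$ with $\sigma\in\Sigma_k(X)$. For $k=K$ we omit the index. In that case the Weyl group of $X$ is a subquotient of $W$, so the angle between two spherical roots is at least $\pi/2$. Only the rays spanned by the spherical roots will matter.

\emph{Central automorphisms} (\cite[Cor.~6.5]{Kno96}, \cite[Thm.~11.7]{KK}). Let $k=K$. A birational $G$-automorphism is \emph{central} if it acts by a scalar on every $B$-semiinvariant function. The elements of $\Xi(X)$ on which all central automorphisms act trivially form a lattice $\Gamma(X)$. It has a basis consisting of positive multiples of the spherical roots. It lies in the root lattice of $G$, since the center of $G$ acts by central automorphisms.

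\begin{definition}
Let $Q=LU\supseteq P$ be a parabolic $k$-subgroup and $E$ a $k$-dense elementary $L$-variety. A \emph{$(Q,E)$-variety} is a $k$-dense $G$-variety $X$ with $Q_k(X)=Q$, together with an $L$-isomorphism $k(X)^U\cong k(E)$. An \emph{isomorphism} of $(Q,E)$-varieties is a $G$-equivariant birational map over $k$ which induces the identity on $k(E)$.
\end{definition}

\emph{In Sections \ref{sec:structure}--\ref{sec:ex}, we assume $k=K$ and fix $Q$ and $E$.} Then $L_0:=[L,L]$ acts trivially on $E$, and $E$ is birationally the product of a quotient torus of $L$ and a variety with trivial action. Put $F:=K(E)$, let $\Xi$ be its lattice of weights, and let $F_\chi$ be the weight space for $\chi\in\Xi$. Let $\fq^-=\fl\oplus\fu^-$ be opposite to $\fq$.

Let $S^p\subseteq S$ be the set of simple roots of $L$. The elements of $S\setminus S^p$ will be called \emph{nodes}. For $\gamma=\sum_{\alpha\in S}\gamma_\alpha\alpha$, the \emph{height} of $\gamma$ is $\sum\gamma_\alpha$, and the \emph{nodes of $\gamma$} are the nodes $\alpha$ with $\gamma_\alpha\ne0$. Since $\Xi$ is orthogonal to $S^p$, an element of $\Xi_\QQ\cap\QQ S$ is determined by its coefficients at the nodes. Hence:
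\begin{equation}\label{eq:nodes}
\text{$n$ linearly independent elements of $\Xi_\QQ\cap\QQ S$ involve at least $n$ nodes.}
\end{equation}
For a set $J$ of nodes, $L_JU_J\supseteq Q$ is the parabolic whose Levi part has simple roots $S^p\cup J$, and $V_J:=U\cap L_J$.

\section{The structure equation}\label{sec:structure}

Let $Z:=U\times E$, and regard $E$ as the slice $\{1\}\times E$. The tangent space of $Z$ at the generic point of the slice is
\[
\cT:=\cD\oplus(\fu\otimes F),\qquad\cD:=\Der_K(F).
\]
The action of $\fq$, restricted to the slice, maps $\fl$ to $\cD$ and is the inclusion on $\fu$. We extend it by zero on $\fu^-$ to a linear map $\vartheta_0:\fg\to\cT$.

\begin{definition}
A \emph{structure} on $E$ is an $L$-equivariant linear map $\Ups:\fu^-\to\cT$.
\end{definition}

Given $\Ups$, extend it by zero on $\fq$ and put $\vartheta:=\vartheta_0+\Ups$. There is a unique $Q$-equivariant linear map $\xi\mapsto\xi_Z$ from $\fg$ to the rational vector fields on $Z$ which restricts to $\vartheta$ on the slice. On $\fq$ it is the given action. The expression $[\xi_Z,\eta_Z]-[\xi,\eta]_Z$ is $Q$-equivariant and vanishes for $\xi\in\fq$. It is therefore determined by its restriction to the slice, a map $\kappa:\wedge^2\fu^-\to\cT$ which we call the \emph{curvature} of $\Ups$. A structure is \emph{flat} if $\kappa=0$, i.e., if it defines an action of $\fg$ on $K(Z)$.

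To compute $\kappa$, extend $\vartheta$ linearly over $F$ and write $\vartheta=\vartheta'+\vartheta''$ with components in $\cD$ and $\fu\otimes F$. The vector field of $\xi^\natural:=\xi-\vartheta''(\xi)\in\fg\otimes F$ is tangent to the slice. Thus,
\begin{equation}\label{eq:kappa}
\kappa(\xi,\eta)=[\vartheta'(\xi),\vartheta'(\eta)]-\vartheta\big([\xi^\natural,\eta^\natural]+\vartheta'(\xi)\eta^\natural-\vartheta'(\eta)\xi^\natural\big).
\end{equation}

The Lie algebra $\fu^-$ acts $F$-linearly on $\cT$ by $\xi\cdot\cD=0$ and $\xi\cdot x=\vartheta_0([\xi,x])$ for $x\in\fu$. This is the isotropy representation for the structure $\Ups=0$, which belongs to the variety $G\times^{Q^-}E$. Let
\[
C^i:=\Hom(\wedge^i\fu^-,\cT)^{L_0}
\]
be the Chevalley--Eilenberg complex, with differential $d$. We grade it by letting $T$ act on $\fu^-$ and $\fu$, but not on $F$ and $\cD$. The \emph{degrees} $\gamma$ of this grading are sums of positive roots and are orthogonal to $S^p$. We write $H^i_\gamma$ for the cohomology in degree $\gamma$.

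A cochain is $L$-equivariant if and only if the coefficients (functions and derivations) of its component of degree $\gamma$ have weight $-\gamma$. An equivariant coboundary is the coboundary of an equivariant cochain. The \emph{degrees of $\Ups$} are the $\gamma$ with $\Ups_\gamma\ne0$. They are non-zero and lie in $\Xi$.

\begin{lemma}\label{lem:MC}
For every structure $\Ups$:
\begin{enumerate}[noitemsep]
\item $\kappa_\gamma-d\Ups_\gamma$ is a sum of terms formed from at least two components $\Ups_\mu$, with degrees adding up to $\gamma$, by taking products and applying derivations.
\item If $\kappa_\mu=0$ for all $\mu$ of smaller height than $\gamma$, then $d\kappa_\gamma=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first part is read off from \eqref{eq:kappa}. For the second, take the component of degree $\gamma$ in the Jacobi identity for three vector fields $\xi_Z$ with $\xi\in\fu^-$. By assumption, only their parts of degree zero act on the curvature. These vanish along the slice and act on $\cT$ by the isotropy representation.
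\end{proof}

The $Q$-equivariant birational automorphisms of $Z$ over $E$ are the maps $(u,e)\mapsto(u\exp x(e),e)$ with $x\in(\fu\otimes F)^L$. We call them \emph{gauge transformations}. Such a transformation replaces $\Ups$ by
\begin{equation}\label{eq:gauge}
\Ups+dx+\dots,
\end{equation}
where the omitted terms are homogeneous expressions of order at least two in $x$ and $\Ups$, of the same kind as in Lemma~\ref{lem:MC}. It does not change the components of $\kappa$ of lowest height.

The component $x_\gamma$ of $x$ vanishes unless $\gamma$ is a root whose root space $\fg_\gamma$ is fixed by $L_0$. If such a root is not simple, then $[\fu^-,\fg_\gamma]\not\subseteq\fq^-$. Hence we can fix a linear form $\lambda_\gamma$ on $C^1_\gamma$, with constant coefficients and depending only on the $\fu$-component, such that $\lambda_\gamma(dx_\gamma)=x_\gamma$.

If $\gamma=\eps$ is a node, we identify $x_\eps$ with a function in $F_{-\eps}$. Then $dx_\eps(f_\eps)$ is the derivation $-x_\eps h_\eps$. For each node $\eps\in\Xi_\QQ$, we fix a semiinvariant $\varphi_\eps\in F^*$ whose weight is a positive multiple of $\eps$.

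\begin{definition}
A structure is \emph{normal} if $\lambda_\gamma(\Ups_\gamma)=0$ whenever $\lambda_\gamma$ is defined. It is \emph{reduced} if, in addition, $\vartheta'(f_\eps)\varphi_\eps=0$ for all nodes $\eps\in\Xi_\QQ$.
\end{definition}

Induction on the height in \eqref{eq:gauge} gives:

\begin{lemma}\label{lem:normal}
Let $\Ups$ be a structure. For every choice of \emph{parameters} $x_\eps\in F_{-\eps}$, one for each node, there is a unique gauge transformation with these components which makes $\Ups$ normal. It is obtained from $\Ups$ and the $x_\eps$ by homogeneous expressions as above. The result is reduced for exactly one choice of parameters, and then $x_\eps$ is a constant multiple of $\vartheta'(f_\eps)\varphi_\eps/\varphi_\eps$.
\end{lemma}

Suppose that the degrees of $\Ups$ lie in a strictly convex cone. The \emph{restriction} of $\Ups$ to a face is obtained by omitting all components outside of it. By homogeneity, restriction commutes with taking the curvature. It also commutes with normalization, provided that $x_\eps=0$ for all nodes outside of the cone.

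In particular, the components whose nodes lie in a set $J$ form the \emph{$J$-part} of $\Ups$. It is a structure for the group $L_J$, and it describes the vector fields of $\fl_J$ on $Z/U_J=V_J\times E$.

\begin{proposition}\label{prop:dictionary}
\
\begin{enumerate}[noitemsep]
\item Every $(Q,E)$-variety determines a flat reduced structure. Two $(Q,E)$-varieties are isomorphic if and only if their reduced structures are equal, and then the isomorphism is unique.
\item A flat structure comes from a $(Q,E)$-variety if, for every node $\eps$, its $\eps$-part comes from an $L_\eps$-variety.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{i)} The identification of a $(Q,E)$-variety with $Z$ is unique up to a gauge transformation. A birational map is $G$-equivariant if it is $\fg$-equivariant. Now use Lemma~\ref{lem:normal}.

\emph{ii)} Let $\omega$ be the product of an invariant volume form on $U$ and a $T$-invariant rational volume form on $E$. For $\xi\in\fg$, let $m(\xi)\in K(Z)$ be the divergence of $\xi_Z$ with respect to $\omega$. This defines a $U$-equivariant rational map $m$ from $Z$ to $\fg^*$. On $\fq$, the linear form $m(z)$ is, up to sign, the sum $\chi$ of the roots of $\fu$. Since $\chi$ is orthogonal to none of these roots, $U$ acts simply transitively on $\chi+\fq^\perp$. Therefore, the field $K(Z)$ is generated by $F$ and the functions $m(\xi)$.

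Let $\eps$ be a node and $f=f_\eps$. We claim that the formal flow $\exp(tf):K(Z)\to K(Z)[[t]]$ takes values in $K(Z)(t)$. By assumption, this holds on $K(Z/U_\eps)$, which contains $F$. The contraction of $\omega$ with $\wedge^{\rm top}\fu_\eps$ is a volume form on $Z/U_\eps$, and $f$ annihilates $\wedge^{\rm top}\fu_\eps$. Hence $\exp(tf)\omega=r\omega$ with $r\in K(Z/U_\eps)(t)$. Putting $\xi(t):=\Ad(\exp tf)\xi$, we get
\[
\exp(tf)\,m(\xi)=m(\xi(t))+r^{-1}\,\xi(t)_Zr\in K(Z)(t),
\]
which proves the claim.

Thus, $e_\alpha$ and $f_\alpha$ generate birational actions of the additive group for all $\alpha\in S$. These normalize the vector fields of $\fg$ through the adjoint action. Every root vector is conjugate under them to a multiple of a simple one, so it has a rational flow as well. Since $T$ acts on $Z$, the coordinates of the big cell give a rational map from $G\times Z$ to $Z$ whose expansion at $1\in G$ is the formal action of $\fg$. This is a birational action of $G$ which extends that of $Q$.
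\end{proof}

\section{Valuations and boundary degenerations}\label{sec:val}

Let $v$ be a $T$-invariant valuation of $F$ which is \emph{geometric}, i.e., a non-negative rational multiple of the valuation of a divisor. For a derivation $\partial$, put $v(\partial):=\inf_{f\ne0}\,(v(\partial f)-v(f))$. For a structure $\Ups$, let $v(\Ups)$ be the minimum of $v$ over its coefficients. By Lemma~\ref{lem:normal}, the condition $v(\Ups)\ge0$ is preserved when we pass to the reduced structure.

Let $\Ups$ be the reduced structure of $X$ and assume $v(\Ups)\ge0$. Extend $v$ to $K(Z)$ by $v(\sum u_if_i):=\min v(f_i)$, where the $u_i$ form a basis of $K[U]$ and $f_i\in F$. Then $v(\xi_Zf)\ge v(f)$ for all $\xi\in\fg$, so the extension is $G$-invariant (\cite[3.2]{LV83}). If it is non-trivial, it belongs to a $G$-stable divisor in a model of $X$ (\cite[Kor.~7.2]{Kno93}). The field of fractions of $\gr_vK(X)$ is the function field of the normal bundle of that divisor.

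We denote this $G$-variety by $\gr_vX$. It is a $(Q,E')$-variety, where $K(E')$ is the field of fractions of $\gr_vF$. Its reduced structure is the initial form of $\Ups$. The degrees of this initial form are the $\gamma$ with $v(\Ups_\gamma)=0$.

\begin{proposition}\label{prop:cone}
Let $\Ups$ be the reduced structure of a $(Q,E)$-variety $X$.
\begin{enumerate}[noitemsep]
\item The degrees of $\Ups$ span the same convex cone as $\Sigma(X)$.
\item Every degree is a sum of elements of $\NN S$, each lying on the ray of a spherical root.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{i)} An element $v\in\Hom(\Xi,\QQ)$ defines a $T$-invariant valuation of $F$ which is trivial on $F_0$, and $v(\Ups_\gamma)=-v(\gamma)$ for every degree $\gamma$. If $v(\Ups)\ge0$, then $v\in\cZ(X)$ by the construction above.

Conversely, let $0\ne v\in\cZ(X)$. By \cite[Lemma~6.4]{KK}, there is a choice of slice such that the product of $U$ with the partial compactification of $E$ defined by $v$ is open in a model of $X$, and the added divisor is $G$-stable. For this slice we have $v(\Ups)\ge0$, and the same then holds for the reduced structure. So $\cZ(X)$ is defined by the inequalities $\gamma\le0$.

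\emph{ii)} A central automorphism induces a translation on $E$. It transforms $\Ups$ into a reduced structure which is gauge equivalent to $\Ups$, hence equal to it. So all degrees lie in $\Gamma(X)$. Now use \emph{i)} and the basis of $\Gamma(X)$ from Section~\ref{sec:notation}.
\end{proof}

Let $I\subseteq\Sigma(X)$, and let $v$ lie in the relative interior of the face $\cZ(X)\cap I^\perp$. Sending each semiinvariant to its initial form identifies $E'$ with $E$.

\begin{definition}
The \emph{boundary degeneration} $X_I$ is the $(Q,E)$-variety $\gr_vX$.
\end{definition}

Its reduced structure is the restriction of $\Ups$ to the face spanned by $I$. Hence $X_I$ does not depend on $v$, we have $\Sigma(X_I)=I$, and $(X_I)_{I'}=X_{I'}$ for $I'\subseteq I$. For spherical varieties, these are the boundary degenerations of \cite{SV17} and \cite[\S12]{KK}. We write $\Ups^\sigma$ for the restriction of $\Ups$ to the ray of $\sigma$.

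The next result is a valuative criterion for varieties with two spherical roots.

\begin{proposition}\label{prop:polygon}
Let $\Ups$ be the reduced structure of a $(Q,E)$-variety $X$ with $\Sigma(X)=\{\sigma,\tau\}$. Let $v$ be a $T$-invariant geometric valuation of $F$ with $v(\Ups^\sigma)\ge0$ and $v(\Ups^\tau)\ge0$. Then $v(\Ups)\ge0$.
\end{proposition}

\begin{proof}
For $s\in\Hom(\Xi,\QQ)$, let $v_s$ be the $T$-invariant valuation with $v_s(f)=v(f)-s(\chi)$ for $f\in F_\chi$. It is geometric, and $v_s(\Ups_\gamma)=v(\Ups_\gamma)+s(\gamma)$. Modulo $\sigma^\perp\cap\tau^\perp$, the set
\[
\Pi:=\{s\mid v_s(\Ups)\ge0\}
\]
is an unbounded polygon. The inner normals of its edges are degrees of $\Ups$, and those of the two unbounded edges lie on the rays of $\sigma$ and $\tau$.

Let $s$ be a vertex. The degrees of $\gr_{v_s}X$ span the cone between the normals of the two adjacent edges. By Proposition~\ref{prop:cone}, these normals are multiples of the spherical roots of $\gr_{v_s}X$. So they enclose an angle of at least $\pi/2$. The angle between $\sigma$ and $\tau$ is less than $\pi$, and therefore $\Pi$ has only one vertex. Thus, $\Pi$ is defined by the inequalities coming from $\Ups^\sigma$ and $\Ups^\tau$. In particular, $0\in\Pi$.
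\end{proof}

\section{Cohomology}\label{sec:coh}

The definition of the complex $C^\bullet$ makes sense for any field $F\supseteq K$, any $F$-vector space $\cD$, and any linear map $\fl/\fl_0\to\cD$. We will need the first lemma in this generality.

\begin{lemma}\label{lem:kostant}
Assume $H^i_\gamma\ne0$, and let $J$ be the set of nodes of $\gamma$. Then $|J|\le i+1$. If $|J|=i+1$, then:
\begin{enumerate}
\item $H^i_\gamma$ embeds into $H^i(\fu^-,\fg/\fq^-)^{L_0}_\gamma\otimes_KF$.
\item We have $\gamma=\varrho-w\varrho+\nu$, where $w$ is a product of the reflections $s_\alpha$, $\alpha\in J$, each occurring once, and one of the following holds.
\begin{enumerate}[noitemsep]
\item No element of $S^p$ is adjacent to $J$, and $\nu$ is a negative root or zero. If the center of $\fl\cap[\fl_J,\fl_J]$, tensored with $F$, injects into $\cD$, then $\nu\ne0$.
\item Some elements of $S^p$ are adjacent to $J$, they all lie in one connected component $S'$ of $S^p$, and $\nu$ is the highest root of $S'$.
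\end{enumerate}
\end{enumerate}
\end{lemma}

\begin{proof}
The part of the complex in degree $\gamma$ involves only roots of $L_J$. So we may replace $\fg$ by $[\fl_J,\fl_J]$. Extend scalars to $F$, and let $\fh$ be the kernel of $\vartheta_0$. Then $\fh=\fu^-\oplus\fl_0\oplus\ft_0$ with $\ft_0$ in the center of $\fl$, and $\fu^-$ acts trivially on $\cT/\vartheta_0(\fg)$. By the long exact sequences, one of the spaces
\[
H^i(\fu^-),\qquad H^i(\fu^-,\fg),\qquad H^{i+1}(\fu^-,\fh)
\]
contains a non-zero $L_0$-fixed vector of weight $\gamma$.

By Kostant's theorem \cite{Kos61}, the $j$-th cohomology of $\fu^-$ with values in the simple $\fg$-module of lowest weight $\lambda$ is a sum of simple $\fl$-modules. Their lowest weights are $\varrho-w\varrho+w\lambda$ for certain $w\in W$ of length $j$. Only simple roots whose reflections occur in $w$ appear in $\varrho-w\varrho$ and in $w\lambda-\lambda$. Moreover, all weights of a simple $\fl$-module have the same coefficients at the nodes. Hence a weight of $H^i(\fu^-)$ or of $H^i(\fu^-,\fg)$ has a positive coefficient at no more than $i$ nodes.

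Assume $|J|>i$. Then $H^i(\fu^-,\cD)_\gamma=0$, which gives \emph{i)}, and the third space must occur. Filter $\fh$ by submodules whose successive quotients are simple $\fl$-modules with trivial action of $\fu^-$. We find that $\gamma=\varrho-w\varrho+\nu$, where $w$ has length $i+1$ and $\nu$ is the highest weight of one of these quotients. So $\nu$ is a root of $\fu^-$, or the highest root of a component of $S^p$, or $\nu=0$ and $\ft_0\ne0$. In all cases, its coefficients at the nodes are non-positive. Thus, every $s_\alpha$ with $\alpha\in J$ occurs in $w$. It follows that $|J|=i+1$ and that $w$ is as claimed.

If no element of $S^p$ is adjacent to $J$, then $\nu$ is orthogonal to $S^p$, and we are in case \emph{a)}. If $\delta\in S^p$ is adjacent to $J$, then $\<\gamma,\delta^\vee\>=0$ forces $\gamma_\delta>0$. Hence $\nu_\delta>0$, and we are in case \emph{b)}.
\end{proof}

We return to $F=K(E)$. The following statement contains all of the combinatorics that we need.

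\begin{proposition}\label{prop:simple}
Let $n\in\{2,3\}$, and let $\Ups^1,\ldots,\Ups^n$ be non-zero flat reduced structures whose degrees lie on $n$ linearly independent rays. Let $\gamma=\gamma_1+\ldots+\gamma_n$ with $0\ne\gamma_j\in\NN S$ on the $j$-th ray, and assume $H^{n-1}_\gamma\ne0$. Then $\gamma$ has exactly $n$ nodes, and one of the rays contains a node $\alpha$ with $\<\gamma,\alpha^\vee\>>0$.
\end{proposition}

\begin{proof}
Let $J$ be the set of nodes of $\gamma$. Then $|J|=n$ by \eqref{eq:nodes} and Lemma~\ref{lem:kostant}. The center of $\fl\cap[\fl_J,\fl_J]$ has dimension $n$, and the $\gamma_j\in\Xi_\QQ$ form a basis of its dual. So this center, tensored with $F$, injects into $\cD$. The same then holds for all subsets of $J$, and the case $\nu=0$ of Lemma~\ref{lem:kostant} will not occur.

For a node $\alpha$, consider the linear form
\[
\ell_\alpha(x):=\<x,\alpha^\vee\>-x_\alpha=-(s_\alpha x)_\alpha.
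\]
We have $\ell_\alpha(\alpha)=1$, and $\ell_\alpha(\beta)\le0$ for all other positive roots $\beta$. Furthermore,
\begin{equation}\label{eq:ell}
\ell_\alpha(\varrho-w\varrho)=1-(\varrho-s_\alpha w\varrho)_\alpha\le1.
\end{equation}
Equality holds if $w$ is a product of distinct simple reflections beginning with $s_\alpha$. Note that $\ell_\alpha(\gamma)\ge0$ implies $\<\gamma,\alpha^\vee\>>0$ for $\alpha\in J$.

Let $\sigma_j$ be the lowest degree of $\Ups^j$. The corresponding component is a cocycle by Lemma~\ref{lem:MC}. It is not a coboundary, since $\Ups^j$ is reduced. Hence $H^1_{\sigma_j}\ne0$, and $\sigma_j$ has at most two nodes.

Suppose that $\sigma_j$ involves no element of $S^p$. We claim that it is a multiple of a root. This is clear if it has one node. If it has two, then $\sigma_j=\varrho-w\varrho+\nu$ with $\varrho-w\varrho=\eps+(1-\<\eps,\eps'^\vee\>)\eps'$ and $\nu$ a negative root. Both coefficients of $\sigma_j$ are positive, so $\nu=-\eps'$ and $\sigma_j=s_{\eps'}\eps$. This proves the claim. Therefore:
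\begin{equation}\label{eq:star}
\text{if $\gamma_j$ involves no element of $S^p$ and $\ell_\alpha(\gamma_j)>0$, then $\gamma_j\in\NN\alpha$.}
\end{equation}
Now write $\gamma=\varrho-w\varrho+\nu$ as in Lemma~\ref{lem:kostant}.

\emph{Case a).} Let $w$ begin with $s_\alpha$. Then $\ell_\alpha(\gamma)=1+\ell_\alpha(\nu)\ge0$. The $\gamma_j$ form a basis of $\QQ J$, on which $\ell_\alpha$ is non-zero. So $\ell_\alpha(\gamma_j)>0$ for some $j$, and we are done by \eqref{eq:star}.

\emph{Case b).} The diagram $S'$ is a proper part of a connected Dynkin diagram, so it is not of type $\mathsf E_8$, $\mathsf F_4$, or $\mathsf G_2$. Hence its highest root $\nu$ has a coefficient equal to $1$. If some $\gamma_j$ involves an element of $S'$ or a node adjacent to $S'$, then it involves all of $S'$, because it is orthogonal to $S'$. This happens, therefore, for exactly one $j$, say $j=1$, and the $S'$-part of $\gamma_1$ is $\nu$. By linear independence, exactly one node $\alpha_1\in J$ is adjacent to $S'$, and $\gamma_2,\ldots,\gamma_n$ form a basis of $\QQ J'$, where $J':=J\setminus\{\alpha_1\}$.

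Suppose first that some reduced word for $w$ begins with $s_\alpha$, where $\alpha\in J'$. Then $\ell_\alpha(\gamma)=1$. We claim that $\ell_\alpha(\gamma_1)\le1$. This is clear if $\alpha$ is not a node of $\gamma_1$. Otherwise $\sigma_1$ has two nodes, so $\sigma_1=\varrho-w'\varrho+\nu$ by Lemma~\ref{lem:kostant}. Comparing the $S'$-parts gives $\sigma_1=\gamma_1$, and the claim follows from \eqref{eq:ell}. We obtain $\ell_\alpha(\gamma_2+\ldots+\gamma_n)\ge0$ and conclude as in case \emph{a)}.

It remains to exclude the possibility that every reduced word for $w$ begins with $s_{\alpha_1}$. Write $\varrho-w\varrho=\sum_{\alpha\in J}c_\alpha\alpha$. Then
\[
c_\alpha=1+\textstyle\sum_\eps c_\eps\,|\<\eps,\alpha^\vee\>|,
\]
where $\eps$ runs through the nodes whose reflections stand to the right of $s_\alpha$ in $w$. In our situation, $\alpha_1$ has a neighbor $\alpha_2\in J'$, so $c_{\alpha_1}\ge2$. If $\delta\in S'$ is adjacent to $\alpha_1$, then
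\[
c_{\alpha_1}|\<\alpha_1,\delta^\vee\>|=\<\nu,\delta^\vee\>\le2.
\]
Thus, $c_{\alpha_1}=2$ and $\<\alpha_1,\delta^\vee\>=-1$, and $\nu$ is twice the fundamental weight of $\delta$. So $S'$ is of type $\mathsf C_r$ with $r\ge1$, and $\delta$ is its first vertex. Moreover, $c_{\alpha_2}=1$, and $\alpha_1$ has no other neighbor in $J'$. A third node would either increase $c_{\alpha_2}$ or could be moved to the front of $w$. Hence $n=2$, $\gamma_2=\alpha_2$, and $\gamma_1=2\alpha_1+\nu$.

The diagram $\{\alpha_1\}\cup S'$ is of type $\mathsf A_2$ or $\mathsf C_{r+1}$, and the parabolic defined by $S'$ is the stabilizer of a line in the standard representation $V$. In the proof of Lemma~\ref{lem:kostant} for the degree $\sigma_1$, the module $\fg/\fh$ is then the tangent space of $V\setminus\{0\}$, i.e., $V$ twisted by a character. So both $\fg/\fh$ and the trivial module $\cT/\vartheta_0(\fg)$ induce sums of line bundles on $\PP(V)$. The $L_0$-fixed part of their first $\fu^-$-cohomology in a given degree is the invariant part of the first cohomology of a twist of these bundles. Since $\dim\PP(V)\ge2$, it vanishes. Thus, $H^1_{\sigma_1}=0$, a contradiction.
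\end{proof}

\section{Regularity along colors}\label{sec:colors}

In this section, $\Et$ denotes a smooth $L$-variety, with $L_0$ acting trivially, which has an equivariant, dominant, generically finite rational map to $E$. Furthermore, $D\subset\Et$ is a $T$-stable prime divisor with local ring $\cO$ and valuation $v$. Derivations of $F$ extend uniquely to $K(\Et)$. So structures on $E$ can be pulled back to $\Et$, where more gauge transformations are available.

A structure on $\Et$ is called \emph{regular} if its coefficients are elements or derivations of $\cO$. It is called \emph{tangent} if, in addition, these derivations preserve the maximal ideal, i.e., if $v(\Ups)\ge0$. For a structure pulled back from $E$, the latter condition can be tested with the restriction of $v$ to $F$, because the characteristic is zero. By Lemma~\ref{lem:normal}, normalization with parameters in $\cO$ preserves both properties.

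We say that a node $\beta$ \emph{moves $D$} if the $\beta$-part of the structure is regular and the derivation $\vartheta'(f_\beta)$ is not tangent to $D$. This derivation has degree $\beta$, so $\beta$ is then orthogonal to $S^p$.

\begin{lemma}\label{lem:moves}
If a regular flat structure is not tangent, then some node moves $D$.
\end{lemma}

\begin{proof}
For $u\in U$, we have $\Ad(u)f_\beta\in f_\beta+\fq$. So if no node moves $D$, all vector fields $(f_\beta)_Z$ are tangent to $U\times D$. Together with $\fq$, they generate $\fg$.
\end{proof}

The next lemma produces the divisors to which this will be applied.

\begin{lemma}\label{lem:pole}
Let $X$ be a $(Q,E)$-variety and $\alpha$ a node which lies on the ray of a spherical root. Let $0\ne o\in F_{-\gamma}$ with $\<\gamma,\alpha^\vee\>>0$. Then there are $\Et$, $D$, and $x_\alpha\in K(\Et)_{-\alpha}$ such that $o$ has a pole along $D$ and such that, after the gauge transformation with parameter $x_\alpha$, the node $\alpha$ moves $D$.
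\end{lemma}

\begin{proof}
Since $\alpha$ is orthogonal to $S^p$, the group $V_\alpha$ is the root subgroup of $\alpha$, and $L_0$ acts trivially on the $L_\alpha$-variety $Y:=X/U_\alpha$. We take $Y$ smooth and embedded into a projective space. By Proposition~\ref{prop:cone}, it has a spherical root, so it is not horospherical. Therefore, the closed subset $L_\alpha\cdot Y^{V_\alpha}$ is proper (\cite[Thm.~8.16]{KK}), and we remove it. We also remove the $L_\alpha$-stable polar divisors of $o$.

If $o$ were now regular on $Y$, it would be a highest weight vector of weight $-\gamma$ in a finite-dimensional $L_\alpha$-module. This is impossible. Hence $o$ has a pole along a \emph{color}, i.e., a prime divisor $D_0$ which is stable under $TV_\alpha$ but not under $L_\alpha$.

The group $V_\alpha$ acts non-trivially on $D_0$. So there is a $T$-semiinvariant homogeneous polynomial $\varphi$ such that $e_\alpha^2\varphi$ vanishes on $D_0$ but $e_\alpha\varphi$ does not. The subset $\{\varphi=0,\ e_\alpha\varphi\ne0\}$ of $Y$ is a smooth $T$-stable hypersurface which is transversal to the $V_\alpha$-orbits. It meets the generic orbit in $D_0$, because $\varphi$ is a non-constant affine function on a lift of that orbit to the affine cone.

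Let $\Et$ be a component of this hypersurface which meets $D_0$, and let $D$ be a component of $\Et\cap D_0$. Then $V_\alpha\times\Et\to Y$ is \'etale. Since $Y$ is birational to $V_\alpha\times E$, the inclusion of $\Et$ consists of a generically finite map to $E$ and a gauge parameter $x_\alpha$. The vector fields of $\fl_\alpha$ pull back to regular vector fields on $V_\alpha\times\Et$. The one of $f_\alpha$ is not tangent to $V_\alpha\times D$, since $D_0$ is not $L_\alpha$-stable.
\end{proof}

Regularity spreads from a node which moves $D$ to the whole structure:

\begin{proposition}\label{prop:spread}
Let $\Ups$ be a normal structure on $\Et$ which is gauge equivalent to the pull-back of the structure of a $(Q,E)$-variety $X$. Assume that the node $\beta$ moves $D$. Then there are parameters $x_\eps$, with $x_\beta=0$, such that the normalization of $\Ups$ with these parameters is regular. One can take $x_\eps=0$ for all nodes $\eps$ for which $\Ups_\eps$ is regular.
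\end{proposition}

\begin{proof}
Let $Y$ be a smooth quasi-projective model of the $L_\beta$-variety $X/U_\beta$. Remove from $X$ the points where the map to $Y$ is undefined and those with non-trivial isotropy in $U_\beta$. The set of points of $Y$ near which $X\to Y$ is a $U_\beta$-torsor is open, dense, and $L_\beta$-stable. So we may assume that it is all of $Y$.

The structure $\Ups$ gives a generically finite, $\fl_\beta$-equivariant rational map $\psi$ from $V_\beta\times\Et$ to the projective closure $\overline Y$. It is defined at the generic point of $V_\beta\times D$, where the vector fields of $\fl_\beta$ are regular. Both the preimage of $\overline Y\setminus Y$ and the ramification locus of $\psi$ are proper closed subsets, and their components are stable under these vector fields. The divisor $V_\beta\times D$ is not stable. Hence $\psi$ is, at its generic point, an \'etale map to $Y$.

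Pull the torsor $X\to Y$ back to a small $L$-stable affine open subset of $\Et$ which meets $D$. There it has an $L$-equivariant section, since $U_\beta$ is unipotent and $L$ is reductive. The resulting map from $U\times\Et$ to $X$ is \'etale along $U\times D$. So it defines a regular structure, which differs from $\Ups$ by a gauge transformation with values in $U_\beta$. Its normalization with parameters zero is still regular. This proves the first assertion.

Now let $\eps\ne\beta$ be a node with $x_\eps\ne0$ such that $\Ups_\eps$ is regular. Then the vector field $x_\eps h_\eps$ is regular. It suffices to show that $x_\eps\in\cO$, since then this parameter can be undone without losing regularity. This is clear if $h_\eps$ does not vanish along $D$.

Otherwise, the coroot $\eps^\vee$ fixes $D$ pointwise. Then the weights of semiinvariant units of $\cO$ are orthogonal to $\eps^\vee$. So there is $c\in\QQ$ with $v(f)=c\<\chi,\eps^\vee\>$ for all semiinvariants $f$ of weight $\chi$. The derivation $\vartheta'(f_\beta)$ has weight $-\beta$ and maps a semiinvariant uniformizer to a unit. This gives $c\<\beta,\eps^\vee\>=1$, and therefore $c<0$. Thus, $v(x_\eps)=-2c>0$.
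\end{proof}

\section{The isomorphism theorem}\label{sec:iso}

\begin{theorem}\label{thm:iso}
Let $k=K$. Let $X$ and $X'$ be $(Q,E)$-varieties with the same spherical roots, and assume that $X_\sigma\cong X'_\sigma$ for each spherical root $\sigma$. Then $X\cong X'$.
\end{theorem}

\begin{proof}
Let $\Ups$ and $\Ups'$ be the reduced structures. They agree on the rays of the spherical roots. Suppose that they are different, and let $\gamma$ be a degree of minimal height in which they differ. By Lemma~\ref{lem:MC}, the difference $c:=\Ups_\gamma-\Ups'_\gamma$ is a cocycle. It is not a coboundary, because both structures are reduced. So $H^1_\gamma\ne0$.

By Lemma~\ref{lem:kostant} and \eqref{eq:nodes}, the degree $\gamma$ involves at most two spherical roots, hence exactly two. Propositions~\ref{prop:cone}\,\emph{ii)} and \ref{prop:simple} yield a node $\alpha$ on the ray of a spherical root with $\<\gamma,\alpha^\vee\>>0$. By Lemma~\ref{lem:kostant}\,\emph{i)}, the class of $c$ has a non-zero coordinate $o\in F_{-\gamma}$ with respect to a $K$-basis of $H^1(\fu^-,\fg/\fq^-)^{L_0}_\gamma$.

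Choose $\Et$, $D$, and $x_\alpha$ as in Lemma~\ref{lem:pole}. By Proposition~\ref{prop:spread}, we can complete $x_\alpha$ to a system of parameters for which the normalization of $\Ups$ is regular. Now normalize $\Ups'$ with the same parameters. The two results have the same $\alpha$-part and the same component in each degree which is a node. So the second one is regular as well, by the last assertion of Proposition~\ref{prop:spread}.

The two normalizations agree in all degrees of smaller height than $\gamma$. In degree $\gamma$, their difference is cohomologous to $c$. Hence $o\in\cO$, contrary to the choice of $D$.
\end{proof}

\section{The existence theorem}\label{sec:ex}

\begin{definition}\label{def:compatible}
Two $(Q,E)$-varieties with one spherical root each are \emph{compatible} if they are isomorphic to $X_\sigma$ and $X_\tau$, respectively, for a $(Q,E)$-variety $X$ with exactly two spherical roots $\sigma,\tau$.
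\end{definition}

\begin{theorem}\label{thm:ex}
Let $k=K$. Let $\cS$ be a finite set of pairwise compatible $(Q,E)$-varieties with one spherical root each. Then there is a $(Q,E)$-variety $X$ whose degenerations $X_\sigma$, $\sigma\in\Sigma(X)$, are precisely the members of $\cS$.
\end{theorem}

\begin{proof}
We may assume $|\cS|\ge3$. Let $\Sigma$ be the set of spherical roots of the members of $\cS$. They lie in $\QQ_{\ge0}S$ and have pairwise angles of at least $\pi/2$. So they are linearly independent. For $\gamma\in\QQ_{\ge0}\Sigma$, the \emph{support} of $\gamma$ is the set of elements of $\Sigma$ which it involves.

For each pair $\{\sigma,\tau\}\subseteq\Sigma$, take the reduced structure of a variety as in Definition~\ref{def:compatible}. These structures agree on common rays, by Proposition~\ref{prop:dictionary}. So they define $\Ups_\gamma$ for all $\gamma$ whose support has at most two elements, and $\kappa_\gamma=0$ in these degrees, however the other components are chosen. Let $\mathcal M$ be the monoid generated by their degrees.

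We define the remaining components $\Ups_\gamma$, $\gamma\in\mathcal M$, by induction on the height, in such a way that $\Ups$ is normal and $\kappa_\gamma=0$. Assume that this has been done below the height of $\gamma$, and put $\Ups_\gamma=0$ for the moment. By Lemma~\ref{lem:MC}, $\kappa_\gamma$ is a cocycle. If it is a coboundary, we can choose $\Ups_\gamma$ as required.

Suppose that the class of $\kappa_\gamma$ in $H^2_\gamma$ is non-zero. By Lemma~\ref{lem:kostant} and \eqref{eq:nodes}, the support $I$ of $\gamma$ has exactly three elements. We restrict $\Ups$ to the face spanned by $I$. By Propositions~\ref{prop:cone}\,\emph{ii)} and \ref{prop:simple}, one of the three rays contains a node $\alpha$ with $\<\gamma,\alpha^\vee\>>0$. Let $\sigma$ and $\tau$ be the other two elements of $I$. As in the proof of Theorem~\ref{thm:iso}, the class of $\kappa_\gamma$ has a non-zero coordinate $o\in F_{-\gamma}$. Choose $\Et$, $D$, and $x_\alpha$ as in Lemma~\ref{lem:pole}. We show that $o\in\cO$, which is a contradiction.

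\emph{Step 1: The two faces containing $\alpha$.} Normalize with the parameter $x_\alpha$, so that $\alpha$ moves $D$. The restriction of $\Ups$ to the face spanned by $\alpha$ and $\sigma$ comes from a $(Q,E)$-variety. By Proposition~\ref{prop:spread}, it becomes regular after a further normalization. For a node $\eps$ outside of this face, the component of degree $\eps$ of the restriction is zero. So the only parameter needed is that of the node on the ray of $\sigma$, if there is one. The same holds for $\tau$. Let $\widetilde\Ups$ be the normalization of $\Ups$ with these at most three parameters. Its degrees lie in the cone spanned by $I$, and it is regular on both faces containing $\alpha$. In particular, it is regular on all three rays.

\emph{Step 2: The third face.} Let $\Ups'$ be the restriction of $\widetilde\Ups$ to the face spanned by $\sigma$ and $\tau$. It is gauge equivalent to the structure of a $(Q,E)$-variety, and its restrictions to the two rays are regular and flat.

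Assume first that one of these restrictions is not tangent. By Lemma~\ref{lem:moves}, a node on that ray moves $D$. All components of $\Ups'$ whose degree is a node are regular, so $\Ups'$ is regular by Proposition~\ref{prop:spread}.

Now assume that both restrictions are tangent. Then the parameters which make $\Ups'$ reduced lie in $\cO$, by Lemma~\ref{lem:normal}. The reduced structure is the given one on $E$, and it is tangent on both rays. By Proposition~\ref{prop:polygon}, it is tangent. Hence $\Ups'$ is regular in this case, too.

\emph{Step 3: The interior.} Let $\mu$ have support $I$ and smaller height than $\gamma$. We show by induction that $\widetilde\Ups_\mu$ is regular. The curvature of $\widetilde\Ups$ vanishes in degree $\mu$, so $d\widetilde\Ups_\mu$ is regular by Lemma~\ref{lem:MC}. Suppose that $\widetilde\Ups_\mu$ has a pole. Then its leading coefficient is a non-zero cocycle in the complex formed with the residue field of $\cO$ and with the fiber of $\Der_K(\cO)$ in place of $F$ and $\cD$. Since $\mu$ has three nodes, Lemma~\ref{lem:kostant} shows that this cocycle is a coboundary. But a non-zero coboundary of degree $\mu$ is not annihilated by $\lambda_\mu$, whereas $\widetilde\Ups$ is normal. So there is no pole.

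The curvature of $\widetilde\Ups$ in degree $\gamma$ is still $\kappa_\gamma$. By Lemma~\ref{lem:MC} and the three steps, $\kappa_\gamma-d\widetilde\Ups_\gamma$ is regular. Hence $o\in\cO$, and the induction is complete.

The complex $C^\bullet$ has only finitely many degrees, so we have constructed a flat reduced structure $\Ups$. For a node $\eps$, the degrees with $\eps$ as their only node lie on a single ray. This ray is extremal in $\Xi_\QQ\cap\QQ_{\ge0}S$ if it occurs at all. Thus, the $\eps$-part of $\Ups$ is either zero or the $\eps$-part of a member of $\cS$. In both cases, it comes from an $L_\eps$-variety. By Proposition~\ref{prop:dictionary}, $\Ups$ is the structure of a $(Q,E)$-variety $X$. By Proposition~\ref{prop:cone}, this variety has the required degenerations.
\end{proof}

\section{Arbitrary ground fields}\label{sec:k}

Now let $k$ be arbitrary. We fix a parabolic $k$-subgroup $Q=LU\supseteq P$ and a $k$-dense elementary $L$-variety $E$.

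Over $K$, the $L$-variety $E$ has its own parabolic $Q_K(E)\subseteq L$ and its own elementary kernel $E^K$. Put $Q^K:=Q_K(E)U$. Every $(Q,E)$-variety $X$ becomes a $(Q^K,E^K)$-variety over $K$, and $Q=Q^KP$ (\cite[Prop.~9.1]{KK} and its proof). The part of its structure which belongs to $L$ is the structure of $E$.

By \cite[Prop.~5.2 and \S10]{KK}, the cone $\cZ_k(X)$ is the intersection of $\cZ_K(X)$ with $\Hom(\Xi_k(X),\QQ)$. The elements of $\Sigma_k(X)$ are the non-zero restrictions to $A$ of the elements of $\Sigma_K(X)$. Those with zero restriction involve only simple roots of $M\subseteq L$, so they are spherical roots of $E$.

For $I\subseteq\Sigma_k(X)$, let $v$ be in the relative interior of $\cZ_k(X)\cap I^\perp$. Then $\gr_vX$ is defined over $k$. It is a $(Q,E)$-variety by \cite[Lemma~6.4]{KK}, if we identify each $A$-semiinvariant on $E$ with its initial form. We denote it by $X_I$. Over $K$, it is the boundary degeneration for the set of all elements of $\Sigma_K(X)$ whose restriction lies in the span of $I$. Compatibility is defined as in Definition~\ref{def:compatible}.

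\begin{lemma}\label{lem:descent}
Let $X$ and $X'$ be $(Q,E)$-varieties which are isomorphic over $K$ as $(Q^K,E^K)$-varieties. Then they are isomorphic as $(Q,E)$-varieties, and the isomorphism is unique.
\end{lemma}

\begin{proof}
The isomorphism over $K$ is unique by Proposition~\ref{prop:dictionary}. It induces an $L$-automorphism of $E=X/U=X'/U$ which is the identity on $E^K$. By the same proposition, applied to $L$, this automorphism is trivial. So our map is the only $G$-equivariant birational map over $K$ which induces the identity on $E$. It is therefore Galois invariant.
\end{proof}

In particular, $X_I$ does not depend on the choice of $v$. We can now state the main result.

\begin{theorem}\label{thm:main}
Let $k$ be a field of characteristic zero. The map
\[
X\mapsto\{X_\sigma\mid\sigma\in\Sigma_k(X)\}
\]
is a bijection between
\begin{enumerate}[noitemsep]
\item isomorphism classes of $(Q,E)$-varieties, and
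\item finite sets of pairwise compatible isomorphism classes of $(Q,E)$-varieties with one spherical root.
\end{enumerate}
Moreover, $(Q,E)$-varieties have no non-trivial automorphisms.
\end{theorem}

\begin{proof}
The last assertion is part of Lemma~\ref{lem:descent}. Every element of $\Sigma_K(X)$ is a spherical root of $E$ or of some $X_\sigma$ over $K$. So $E$ and the $X_\sigma$ determine all degenerations of $X$ over $K$ with one spherical root. The injectivity now follows from Theorem~\ref{thm:iso} and Lemma~\ref{lem:descent}.

Conversely, let $\cS$ be a set as in \emph{ii)}. If it is empty, take $X=G\times^{Q^-}E$. Otherwise, let $\cS_K$ be the set of all degenerations over $K$, with one spherical root, of the members of $\cS$. Any two elements of $\cS_K$ are degenerations of a common variety, so they are compatible. Theorem~\ref{thm:ex} yields a $(Q^K,E^K)$-variety $X$ over $K$ with these degenerations.

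The $L$-varieties $X/U$ and $E$ have the same degenerations with one spherical root. By Theorem~\ref{thm:iso}, applied to $L$, they are isomorphic, and we identify them. By the same theorem, each member of $\cS$ is a boundary degeneration of $X$, compatibly with the identifications with $E$. Furthermore, each spherical root of $X$ belongs to one of these degenerations.

These properties do not refer to the choice of $B\subseteq P$. Since $E$ and the members of $\cS$ are defined over $k$, they are shared by every Galois conjugate of $X$. As above, they determine $X$ up to a unique isomorphism inducing the identity on $E$. So the isomorphisms between $X$ and its conjugates form a descent datum. It is continuous, because everything is defined over a finite extension of $k$. Hence the field $K(X)$ and the birational action of $G$ descend to $k$.

The resulting $G$-variety is generically a $U$-torsor over $E$. So it is $k$-birational to $U\times E$ and, in particular, $k$-dense. Its parabolic is $Q^KP=Q$. Its spherical roots are the non-zero restrictions of the elements of $\Sigma_K(X)$, i.e., the spherical roots of the members of $\cS$. By Lemma~\ref{lem:descent}, the corresponding degenerations are these members.
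\end{proof}

Twisting the identification with $E$, we obtain the following form of the isomorphism theorem.

\begin{corollary}
Let $X$ and $X'$ be $k$-dense $G$-varieties with $Q_k(X)=Q_k(X')$ and $\Sigma_k(X)=\Sigma_k(X')$. An $L$-equivariant birational map from $X\el$ to $X'\el$ is induced by a $G$-equivariant birational map from $X$ to $X'$ if and only if, for every $\sigma\in\Sigma_k(X)$, it is induced by one from $X_\sigma$ to $X'_\sigma$.

In particular, the group of birational $G$-automorphisms of $X$ is the intersection, inside the group of birational $L$-automorphisms of $X\el$, of the corresponding groups for the $X_\sigma$.
\end{corollary}

\section{Spherical varieties}\label{sec:sph}

A $(Q,E)$-variety has a dense $P$-orbit if and only if $L$ has a dense orbit in $E$. So let $E=L/L_1$, where $L_1\subseteq L$ is a $k$-subgroup containing all unipotent elements of $L(k)$. We call a $k$-subgroup $H\subseteq G$ \emph{adapted} if $QH$ is open in $G$ and $H\cap Q$ is conjugate to $L_1$ under $U(k)$. By \cite[Cor.~4.12]{KK}, every homogeneous $k$-spherical variety is of the form $G/H$ with $H$ adapted, for suitable $Q$ and $L_1$.

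The open $Q$-orbit of a $(Q,E)$-variety contains a $k$-point above the base point of $E$, and this point is unique up to $U(k)$. Thus, the isomorphism classes of $(Q,E)$-varieties correspond to the $U(k)$-conjugacy classes of adapted subgroups. Let $H_\sigma$ denote the class which corresponds to $(G/H)_\sigma$. Then Theorem~\ref{thm:main} becomes:

\begin{corollary}
Two adapted subgroups $H$ and $H'$ are conjugate under $U(k)$ if and only if they have the same spherical roots and $H_\sigma=H'_\sigma$ for each of them. A finite set of classes of adapted subgroups with one spherical root arises from an adapted subgroup if and only if each of its two-element subsets does.
\end{corollary}

For $k=\RR$, this reduces the classification of all real spherical spaces, with reductive isotropy group or not, to those with at most two spherical roots.

\begin{remarks}
\emph{i)} Let $k=K$, so that $E=L/L_1$ is a torus. Take for granted Luna's classification in the case of at most two spherical roots; it rests on the tables of \cite{Akh83,Was96} and on \cite{Lun01}. The $(Q,E)$-varieties with one spherical root $\sigma$ and given combinatorial data then form one orbit under translations of $E$. The translations act on this orbit through a multiple of $\sigma$. Since spherical roots are linearly independent, they act independently on the various $X_\sigma$. Therefore, Theorem~\ref{thm:iso} gives the uniqueness theorem of \cite{Los09}, and Theorem~\ref{thm:ex} gives the existence theorem of \cite{BP16}.

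\emph{ii)} Let $k=K$, and let $E$ be arbitrary. If $\sigma$ is a multiple of a node $\alpha$, then the structure of $X_\sigma$ is its own $\alpha$-part. So $X_\sigma$ is parabolically induced from an action of the group $L_\alpha/L_0$, which has semisimple rank one. Otherwise, all derivations $\vartheta'(f_\eps)$ of $X_\sigma$ vanish. Then every $B$-invariant rational function on $X_\sigma$ is $G$-invariant, and its generic orbits are spherical. Thus, the pieces from which an arbitrary action is assembled are of only these two kinds.
\end{remarks}

\begin{examples}
\emph{i)} The degenerations $X_\sigma$ cannot be replaced by their spherical roots. Let $G=SL(2)\times\mathbf G_m$, and for $m\ge0$ let $H_m$ be the subgroup of all $(\operatorname{diag}(t,t^{-1}),t^{2m})$. The varieties $G/H_m$ all have the same parabolic, the same elementary kernel, and the same spherical root. They are pairwise non-isomorphic.

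\emph{ii)} Luna \cite{Lun96} has shown that, over $K$, every wonderful variety is spherical. Knop and Kr\"otz ask whether this extends to other fields, i.e., whether the orbit structure of a smooth standard embedding forces a variety to be $k$-spherical (\cite[Remarks~11.6\,\emph{iv)}]{KK}). Standard embeddings are in general not complete, but over $\RR$ their sets of real points are compact. With completeness understood in this sense, the answer is negative.

Let $k=\RR$, and let $G$ be $SL(2,\CC)$, regarded as an $\RR$-group. Then $N$ is a two-dimensional vector group on which $A$ acts by scalars. So the $AN$-variety $AN/A=N$ has the equivariant completion $\PP^1\times\PP^1$. Put
\[
\overline X:=G\times^{AN}(\PP^1\times\PP^1).
\]
This is a smooth variety with open orbit $G/A$. Its boundary consists of two smooth divisors which meet transversally, and the four strata are $\RR$-dense orbits. Moreover, $\overline X(\RR)$ is a $\PP^1(\RR)^2$-bundle over $SU(2)$, hence compact. Nevertheless, $\dim G/A=5$ and $\dim P=4$, so $\overline X$ is not $\RR$-spherical.
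\end{examples}

\begin{thebibliography}{KKPS19}

\bibitem[Akh83]{Akh83} D. Akhiezer, \emph{Equivariant completions of homogeneous algebraic varieties by homogeneous divisors}, Ann. Global Anal. Geom. \textbf{1} (1983), 49--78.

\bibitem[AB05]{AB05} V. Alexeev and M. Brion, \emph{Moduli of affine schemes with reductive group action}, J. Algebraic Geom. \textbf{14} (2005), 83--117.

\bibitem[ACF18]{ACF18} R. Avdeev and S. Cupit-Foutou, \emph{New and old results on spherical varieties via moduli theory}, Adv. Math. \textbf{328} (2018), 1299--1352.

\bibitem[BT65]{BT65} A. Borel and J. Tits, \emph{Groupes r\'eductifs}, Publ. Math. IH\'ES \textbf{27} (1965), 55--150.

\bibitem[BG22]{BG22} M. Borovoi and G. Gagliardi, \emph{Existence of equivariant models of spherical varieties and other $G$-varieties}, Int. Math. Res. Not. (2022).

\bibitem[BP16]{BP16} P. Bravi and G. Pezzini, \emph{Primitive wonderful varieties}, Math. Z. \textbf{282} (2016), 1067--1096.

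\bibitem[Bri90]{Bri90} M. Brion, \emph{Vers une g\'en\'eralisation des espaces sym\'etriques}, J. Algebra \textbf{134} (1990), 115--143.

\bibitem[\v CS09]{CS09} A. \v Cap and J. Slov\'ak, \emph{Parabolic geometries I}, Math. Surveys Monogr. 154, Amer. Math. Soc., 2009.

\bibitem[CF09]{CF09} S. Cupit-Foutou, \emph{Wonderful varieties: a geometrical realization}, arXiv:0907.2852.

\bibitem[Kno93]{Kno93} F. Knop, \emph{\"Uber Bewertungen, welche unter einer reduktiven Gruppe invariant sind}, Math. Ann. \textbf{295} (1993), 333--363.

\bibitem[Kno94]{Kno94} F. Knop, \emph{The asymptotic behavior of invariant collective motion}, Invent. Math. \textbf{116} (1994), 309--328.

\bibitem[Kno96]{Kno96} F. Knop, \emph{Automorphisms, root systems, and compactifications of homogeneous varieties}, J. Amer. Math. Soc. \textbf{9} (1996), 153--174.

\bibitem[KK]{KK} F. Knop and B. Kr\"otz, \emph{Reductive group actions}, arXiv:1604.01005. The numbering refers to the revised version.

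\bibitem[KKPS19]{KKPS19} F. Knop, B. Kr\"otz, T. Pecher, and H. Schlichtkrull, \emph{Classification of reductive real spherical pairs I, II}, Transform. Groups \textbf{24} (2019), 67--114 and 467--510.

\bibitem[Kos61]{Kos61} B. Kostant, \emph{Lie algebra cohomology and the generalized Borel--Weil theorem}, Ann. of Math. \textbf{74} (1961), 329--387.

\bibitem[Los09]{Los09} I. Losev, \emph{Uniqueness property for spherical homogeneous spaces}, Duke Math. J. \textbf{147} (2009), 315--343.

\bibitem[Lun96]{Lun96} D. Luna, \emph{Toute vari\'et\'e magnifique est sph\'erique}, Transform. Groups \textbf{1} (1996), 249--258.

\bibitem[Lun01]{Lun01} D. Luna, \emph{Vari\'et\'es sph\'eriques de type $A$}, Publ. Math. IH\'ES \textbf{94} (2001), 161--226.

\bibitem[LV83]{LV83} D. Luna and Th. Vust, \emph{Plongements d'espaces homog\`enes}, Comment. Math. Helv. \textbf{58} (1983), 186--245.

\bibitem[SV17]{SV17} Y. Sakellaridis and A. Venkatesh, \emph{Periods and harmonic analysis on spherical varieties}, Ast\'erisque \textbf{396} (2017).

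\bibitem[Sat71]{Sat71} I. Satake, \emph{Classification theory of semi-simple algebraic groups}, Marcel Dekker, 1971.

\bibitem[Sum74]{Sum74} H. Sumihiro, \emph{Equivariant completion}, J. Math. Kyoto Univ. \textbf{14} (1974), 1--28.

\bibitem[Tan79]{Tan79} N. Tanaka, \emph{On the equivalence problems associated with simple graded Lie algebras}, Hokkaido Math. J. \textbf{8} (1979), 23--84.

\bibitem[Tit66]{Tit66} J. Tits, \emph{Classification of algebraic semisimple groups}, Proc. Sympos. Pure Math. \textbf{9}, Amer. Math. Soc., 1966, 33--62.

\bibitem[Was96]{Was96} B. Wasserman, \emph{Wonderful varieties of rank two}, Transform. Groups \textbf{1} (1996), 375--403.

\bibitem[Wei55]{Wei55} A. Weil, \emph{On algebraic groups of transformations}, Amer. J. Math. \textbf{77} (1955), 355--391.

\end{thebibliography}

\end{document}
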